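\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Designs with few blocks and the Plotkin bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, if the ratio $k/v$ is a fixed rational number, the divisibility conditions for a $2$-$(v,k,\lambda)$ design are sufficient as soon as the number of blocks is at least a constant times $v$. Up to the constant, this matches Fisher's inequality. The same construction determines the size of the largest $q$-ary code of length $n$ and minimum distance $d$, for every $q\ge 3$ and all $d\ge (1-1/q)n+C(q)$.
\end{abstract}

\maketitle

\section{Introduction}

A $2$-$(v,k,\lambda)$ design is a list of $k$-subsets of a $v$-set, called blocks, such that any two points lie together in exactly $\lambda$ blocks. Blocks may be repeated. The number $r$ of blocks through a point and the total number $b$ of blocks are
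\begin{equation}\label{rb}
r=\frac{\lambda(v-1)}{k-1},\qquad b=\frac{\lambda v(v-1)}{k(k-1)}.
\end{equation}
Both must be integers, and $b\ge v$ if $k<v$, by Fisher's inequality. Our first result says that, for blocks of a fixed density, these conditions become sufficient once Fisher's inequality is strengthened by a constant factor.

\begin{theorem}\label{thmdes}
For every rational number $\rho\in(0,1)$ there is a constant $C=C(\rho)$ with the following property. If $k=\rho v$, $2\le k\le v-2$, the numbers \eqref{rb} are integers and $b\ge Cv$, then a $2$-$(v,k,\lambda)$ design exists.
\end{theorem}

Wilson \cite{W75} proved that the divisibility conditions suffice when $k$ and $\lambda$ are fixed and $v$ is large. When $v$ and $k$ are fixed and $\lambda$ is large, the same holds by work of Graver and Jurkat \cite{GJ} and Wilson \cite{W73}. Kuperberg, Lovett and Peled \cite{KLP} reduced the number of blocks required to a fixed power of $v$, by choosing the blocks at random. One does not expect random blocks to reach the range of Theorem \ref{thmdes}: there are only $e^{O(v^2)}$ lists of $O(v)$ blocks, while each of the $\binom v2$ conditions holds with probability about $v^{-1/2}$.

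Let $A_q(n,d)$ be the largest number of words of length $n$, over an alphabet of size $q$, whose Hamming distances are all at least $d$. One coordinate of $M$ words distinguishes at most
\begin{equation}\label{turan}
t_q(M):=\frac{(q-1)M^2-\omega(M)}{2q}
\end{equation}
pairs, where $\omega(M):=s(q-s)$ and $s$ is the least nonnegative residue of $M$ modulo $q$. For $d>(1-1/q)n$, this gives Plotkin's bound \cite{Plo} in the form
$$
A_q(n,d)\le P_q(n,d):=\max\left\{M:\ d\binom M2\le n\,t_q(M)\right\}.
$$

\begin{theorem}\label{thmcode}
For every integer $q\ge 3$ there is a constant $C=C(q)$ such that
$$
A_q(n,d)=P_q(n,d)\qquad \bigl((1-1/q)n+C\le d\le n\bigr).
$$
\end{theorem}

For $q=2$ and even $d$, Levenshtein \cite{Lev} showed that Plotkin's bound is attained if the Hadamard conjecture is true. See \cite{dLG} for what Paley's matrices give toward this, and \cite{EKLO} for a recent survey on the conjecture. Mackenzie and Seberry \cite{MS} carried Levenshtein's approach over to larger alphabets, where it depends on a supply of generalized Hadamard matrices. Theorem \ref{thmcode} is unconditional, and $q$ need not be a prime power. The constant cannot be omitted, since $P_6(7,6)=36$, whereas a code of that size would give two orthogonal Latin squares of order $6$.

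We do not estimate the constants, and we leave open the ranges $v\le b<Cv$ and $0<d-(1-1/q)n<C$. The first contains the parameters of residual Hadamard designs. Our argument for codes needs three symbols, so it does not cover $q=2$.

Theorem \ref{thmcode} also gives the best distance for a prescribed number of words.

\begin{corollary}\label{cordist}
Let $q\ge 3$. There is a constant $C=C(q)$ such that, for $M\ge 2$ and $n\ge CM$, the largest minimum distance of a $q$-ary code with $M$ words of length $n$ is $\bigl\lfloor n\,t_q(M)/\binom M2\bigr\rfloor$.
\end{corollary}

A design is resolvable if its blocks can be arranged into partitions of the point set. Through the correspondence of Semakov and Zinoviev \cite{SZ} between such designs and equidistant codes, we obtain a resolvable analogue of Theorem \ref{thmdes}.

\begin{corollary}\label{corres}
Let $q\ge 3$. There is a constant $C=C(q)$ such that a resolvable $2$-$(v,k,\lambda)$ design exists whenever $v=qk$, $k\ge2$, $k-1$ divides $\lambda(v-1)$, and $\lambda\ge Cv$.
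\end{corollary}

Both theorems come from one statement about colorings. Write $\Z_q=\Z/q\Z$. A coloring $\gamma:V\to\Z_q$ of a $v$-set $V$ is \emph{equitable} if the sizes of its color classes differ by at most one. We consider two cases, each with a relation $\sim$ on $\Z_q$ and a notion of an \emph{admissible} triple of integers $(v,n,\lambda)$.

\begin{itemize}
\item[(D)] Here $0<\alpha<q$, $\gcd(\alpha,q)=1$, and $s\sim t$ means $s,t\in\{0,\ldots,\alpha-1\}$. Put $\theta=\alpha(q-\alpha)$ and $\delta=\alpha^2n-q^2\lambda$. The triple is admissible if
$$
q\mid v,\qquad q\mid n,\qquad 2\le \alpha v/q\le v-2,\qquad \theta n=\delta(v-1).
$$
\item[(C)] Here $q\ge 3$, and $s\sim t$ means $s=t$. Put $\theta=q-1$ and $\delta=n-q\lambda$. The triple is admissible if
$$
v>q,\qquad \delta(v-1)+n\omega(v)/v\le \theta n\le \delta(v+q).
$$
\end{itemize}
Given a list of colorings, let $N(x,y)$ count its members $\gamma$ with $\gamma(x)\sim\gamma(y)$.

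\begin{theorem}\label{thmcol}
There is a constant $\delta_0=\delta_0(q)$ such that, in either case, for every admissible triple with $\delta\ge\delta_0$, there is a list of $n$ equitable colorings of $V$ with $N(x,y)\le\lambda$ for all $x\ne y$.
\end{theorem}

We prove Theorem \ref{thmcol} by induction on $v$. Each point of a smaller solution is replaced by $m$ points, a bounded number of points is added, and further colorings are taken from difference matrices that have some empty entries. The result is correct except for local errors. These are removed by switching colors in the places that were left empty. The parameter $\delta$ does not change in this step, so nothing is lost as the step is repeated.

The combination of an equidistant code with a difference matrix goes back to Semakov, Zinoviev and Zaitsev \cite{SZZ}. Sums of primes were used to assemble matrices of a prescribed length by de Launey \cite{dL}. Our four-point switches are the trades of Graver and Jurkat \cite{GJ}, and setting colorings aside for them is an instance of the absorption method \cite{RRS}.

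The corollaries are deduced from Theorem \ref{thmcode} in Section \ref{seccor}. Section \ref{seclem} supplies the difference matrices and the switches. The induction is carried out in Section \ref{seccol}, and Section \ref{secmain} translates Theorem \ref{thmcol} into Theorems \ref{thmdes} and \ref{thmcode}.

\section{Proof of Corollaries \ref{cordist} and \ref{corres}}\label{seccor}

Since $\omega(M)\le q^2/4$, we have
\begin{equation}\label{omegabd}
\omega(M)/M\le (q-1)/2\qquad (M\ge q).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cordist}]
Let $d=\lfloor n\,t_q(M)/\binom M2\rfloor$. No larger distance is possible, by Plotkin's count. If $M\le q$, then $d=n$, and constant words will do. If $M>q$, then \eqref{turan} and \eqref{omegabd} give
$$
n\ge d>\Bigl(1-\frac1q\Bigr)n+\frac{n\,(q-1-\omega(M)/M)}{q(M-1)}-1
\ge \Bigl(1-\frac1q\Bigr)n+\frac{n}{3M}-1.
$$
Theorem \ref{thmcode} therefore applies when $n/M$ is large, and $A_q(n,d)=P_q(n,d)\ge M$.
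\end{proof}

\begin{proof}[Proof of Corollary \ref{corres}]
Let $n=\lambda(v-1)/(k-1)$, so that $n\ge Cv$. As $t_q(v)=v(v-k)/2$, we have $n\,t_q(v)/\binom v2=n-\lambda$. Corollary \ref{cordist} provides $v$ words of length $n$ with minimum distance $n-\lambda$. Equality holds in Plotkin's count. Hence each coordinate partitions the words into $q$ blocks of size $k$, and any two words agree in exactly $\lambda$ coordinates.
\end{proof}

\section{Difference matrices and switches}\label{seclem}

A \emph{starred difference matrix} has entries in $\Z_q\cup\{*\}$, at most one star in each column, and the following property. For any two distinct rows, the differences of their entries, over the columns in which neither has a star, take all values in $\Z_q$ equally often. Matrices of this kind with the same number of rows may be placed side by side.

We use the three primes theorem in the following form: for a fixed even number $Q$, every sufficiently large integer $R\equiv 3\pmod Q$ is a sum of three primes, each congruent to $1$ modulo $Q$ and greater than $R/4$. This is classical, and it is a special case of \cite[Cor. 1.7]{GT}.

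\begin{lemma}\label{lemdiff}
Let $L$ be sufficiently large in terms of $q$. There are starred difference matrices with $L$ rows of the following two types.
\begin{itemize}
\item[(a)] Each row has one star, and the number of columns is even and at most $2L+1$.
\item[(b)] Each row has $2q$ stars, and the number of columns is any prescribed multiple $R$ of $2q$ with $R\ge 10qL$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p\ge L$ be a prime with $p\equiv1\pmod{2q}$, and let $\chi:\mathbb F_p^\times\to\Z_q$ be a surjective homomorphism. As in Paley's construction, put $\chi(x-y)$ in row $x$ and column $y$ if $x\ne y$, and a star if $x=y$. Add a column of zeros. For $x\ne x'$, the ratio $(x-y)/(x'-y)$ with $y\ne x,x'$ takes each value of $\mathbb F_p^\times\setminus\{1\}$ once. The zero column accounts for the missing value. Thus any $L$ rows form a starred difference matrix with $p+1$ columns. Taking $p\le 2L$ proves (a).

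For (b), keep this $p$ and let $R'=R-(2q-3)(p+1)-3$. Then $R'\equiv3\pmod{2q}$ and $R'\ge4L$. So $R'=p_1+p_2+p_3$ with primes $p_i\equiv1\pmod{2q}$ greater than $L$. Place the matrices for $p_1,p_2,p_3$ next to $2q-3$ copies of the matrix for $p$.
\end{proof}

In the next lemma we are in case (C), or in case (D) with $q\mid v$.

\begin{lemma}\label{lemswitch}
Let $V$ be the disjoint union of sets $B,X_1,\ldots,X_L$, where $L\ge1$, $|B|\ge4$, and each $|X_i|$ is a multiple of $q$, possibly zero. Put $Y_i=B\cup X_i$ and assume $|Y_i|\le K$. Assume also that $|Y_i|>q$ in case {\rm (C)}, and that $2\le\alpha|Y_i|/q\le|Y_i|-2$ in case {\rm (D)}.

Suppose that a list of equitable colorings of $V$ has disjoint sublists $U_1,\ldots,U_L$, such that the members of $U_i$ agree outside $Y_i$, and their restrictions to $Y_i$ run $c$ times through the equitable colorings of $Y_i$.

Let $E$ be a symmetric integer matrix on $V$ with zero diagonal and total sum zero. If $q\mid v$, assume that its row sums are zero. Suppose that $E$ vanishes on $X_i\times X_j$ for $i\ne j$, and that its entries are bounded in absolute value by $KL$ on $B\times B$ and by $K$ elsewhere.

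If $c$ is sufficiently large in terms of $K$, then the members of the $U_i$ can be replaced by equitable colorings so that $N$ becomes $N+E$, while each point receives the same multiset of colors from each $U_i$ as before.
\end{lemma}

\begin{proof}
Let $[xy]$ denote the matrix with ones at $(x,y)$ and $(y,x)$ and zeros elsewhere. For distinct points $a,a',x,y$, call
$$
[ay]+[a'x]-[ax]-[a'y]
$$
a \emph{square}, and $[ay]-[ax]$ a \emph{path}. Both classes are closed under negation. Fix three points $1,2,3$ of $B$.

Assume first that $q\mid v$. For each pair $x,y\notin\{1,2\}$, clear the entry $E(x,y)$ by subtracting a multiple of $[xy]+[12]-[x1]-[y2]$. After this, the entries at $(1,x)$ and $(2,x)$ are $O_K(1)$ for $x\notin B$, and $O_K(L)$ for $x\in B$. For each $x\notin\{1,2,3\}$, now clear the entry at $(2,x)$ with a multiple of $[2x]+[13]-[1x]-[23]$. The row sums are still zero. This forces the entry at $(1,x)$ to vanish, and then the three entries on $\{1,2,3\}$ as well.

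We have written $E$ as a sum of squares, each lying in some $Y_i$. Of these, $O_K(1)$ meet any given $X_i$, and $O_K(L)$ lie in $B$. By sharing out the latter, we can assign every square to a set $Y_i$ that contains it, with $O_K(1)$ squares for each $i$.

Consider a square assigned to $Y_i$. Choose $\gamma\in U_i$ such that $\{a,x\}$ is the only pair among the four points whose colors are related. This is possible by the assumptions on $|Y_i|$. Let $\gamma'\in U_i$ be obtained from $\gamma$ by exchanging the colors of $a,a'$ and those of $x,y$. Now exchange the colors of $x$ and $y$ in both $\gamma$ and $\gamma'$. Every point keeps its multiset of two colors, and a point outside the square has the same color in both colorings. So the only effect on $N$ is that the related pairs $ax$ and $a'y$ are replaced by $ay$ and $a'x$. This adds the square to $N$. If $c$ is large, we can use fresh members of $U_i$ for every square.

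If $q\nmid v$, we are in case (C). Subtracting multiples of the paths $[xy]-[x1]$, and then of $[1x]-[12]$, reduces $E$ to a multiple of $[12]$, which is zero since the total sum is zero. As before, we can assign $O_K(1)$ paths to each $Y_i$. To add $[ay]-[ax]$ to $N$, choose $\gamma\in U_i$ and distinct colors $t,t',t''$ with $\gamma(a)=\gamma(x)=t$ and $\gamma(y)=t'$, where $t$ occurs more often on $Y_i$ than $t''$. Let $\gamma'\in U_i$ be obtained from $\gamma$ by giving $a$ the color $t''$ and exchanging the colors of $x,y$. Exchanging the colors of $x$ and $y$ in both $\gamma$ and $\gamma'$ has the required effect.
\end{proof}

\section{Proof of Theorem \ref{thmcol}}\label{seccol}

For an admissible triple with $\delta>0$, define $\tau$ and $\sigma$ by
\begin{equation}\label{tausigma}
\tau=n\omega(v)/v,\qquad \theta n=\delta(v-1)+\tau+\sigma.
\end{equation}
Then $\tau,\sigma\ge0$ and $\tau+\sigma\le(q+1)\delta$. In case (D) both are zero.

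Call a family of colorings \emph{balanced} if every point receives all colors equally often from it. An example is the \emph{orbit} $\{\gamma+t:t\in\Z_q\}$ of a coloring $\gamma$. We shall prove by induction on $v$ that, for a suitable $\eta=\eta(q)>0$, the list in Theorem \ref{thmcol} can be given two further properties.
\begin{itemize}
\item[(i)] Apart from fewer than $q$ of its members, it can be partitioned into balanced families of size at most $\eta n$.
\item[(ii)] If $q\mid v$ and $\sigma=\nu q\theta$ with an integer $0\le\nu<2q$, then $V$ has a partition into sets of size $q$, such that $N(x,y)=\lambda-\nu$ for distinct points in the same set, and $N(x,y)=\lambda$ for points in different sets.
\end{itemize}
The size of a balanced family is a multiple of $q$. So in case (D), property (i) implies that the whole list is balanced.

\subsection*{The Gram matrix}
In case (D), let $e(s)=q-\alpha$ for $0\le s<\alpha$ and $e(s)=-\alpha$ for the other colors, and put $\mu=q^2$. In case (C), let the $e(s)$ be the vertices of a regular simplex, with $|e(s)|^2=q-1$ and $\langle e(s),e(t)\rangle=-1$ for $s\ne t$, and put $\mu=q$. In both cases $\sum_s e(s)=0$. Define
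$$
G(x,y)=\sum_\gamma\bigl\langle e(\gamma(x)),e(\gamma(y))\bigr\rangle .
$$
For any list of $n$ equitable colorings that satisfies (i), we have
\begin{equation}\label{gram}
G(x,x)=\theta n,\qquad G(x,y)=-\delta-\mu\bigl(\lambda-N(x,y)\bigr).
\end{equation}
Each of these colorings satisfies $|\sum_x e(\gamma(x))|^2=\omega(v)$. Hence the entries of $G$ add up to $n\omega(v)$, and its row sums vanish if $q\mid v$. With \eqref{tausigma}, this gives
\begin{equation}\label{sums}
\sum_{x}\sum_{y\ne x}\bigl(\lambda-N(x,y)\bigr)=\frac{v\sigma}{\mu},\qquad
\sum_{y\ne x}\bigl(\lambda-N(x,y)\bigr)=\frac{\sigma}{\mu}\quad\text{if } q\mid v.
\end{equation}
In particular, $v\sigma/\mu$ is an even integer, and $\sigma/\mu$ is an integer if $q\mid v$.

\begin{lemma}\label{lemslack}
Let $V$ be partitioned into parts of size at least two, of which at most one has odd size. If $q\mid v$, assume that all the sizes are multiples of $q$. There is a symmetric matrix $S$ of nonnegative integers, which vanishes on the diagonal and between different parts, such that
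$$
\Bigl|S(x,y)-\frac{\sigma}{\mu(|P|-1)}\Bigr|\le 2q
$$
for distinct $x,y$ in a part $P$. Its total sum is $v\sigma/\mu$, and its row sums are $\sigma/\mu$ if $q\mid v$. Moreover, if $N=\lambda-S$ off the diagonal, then {\rm (ii)} holds.
\end{lemma}

\begin{proof}
If $q\nmid v$, round the numbers $\sigma/(\mu(|P|-1))$ up or down, pair by pair, so as to preserve their sum $v\sigma/(2\mu)$. Let $q\mid v$. Under the hypothesis of (ii), divide each part into sets of size $q$, and put $S(x,y)=\nu$ for distinct points of the same set. Otherwise, write $\sigma/\mu=a(|P|-1)+a'$ with $0\le a'<|P|-1$. As $v\sigma/\mu$ is even, so is $|P|\sigma/\mu$ for every part, and therefore so is $|P|a'$. Take $a$ copies of the complete graph on $P$ together with an $a'$-regular simple graph.
\end{proof}

Our aim is a list satisfying (i) with $N=\lambda-S$ off the diagonal. Given a list satisfying (i), let $E$ be the matrix with zero diagonal and
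$$
E(x,y)=\lambda-S(x,y)-N(x,y)\qquad(x\ne y).
$$
By \eqref{sums}, it has the total sum and row sums required in Lemma \ref{lemswitch}. That lemma preserves (i), provided each $U_i$ lies within one balanced family.

\subsection*{The constants and the initial cases}
First choose a multiple $m$ of $2q$ that is large in terms of $q$, and put
$$
h_1=(2q^2\theta+1)m,\qquad \eta=q^{-h_1}.
$$
Then choose $v_1$, $c$ and $\delta_0$ in this order, each sufficiently large in terms of the preceding constants. The symbols $\ll$, $\gg$ and $\asymp$ involve constants that depend only on $q$. Those in $O(\cdot)$ may depend on $q$, $m$ and $v_1$, but never on $c$ or $\delta$. Note that $n\asymp\delta v$.

Let $v<v_1$, and let $Z$ be the number of equitable colorings of $V$. Take each of them $\lfloor n/Z\rfloor$ times. Complete the list with orbits of equitable colorings and fewer than $q$ further equitable colorings. Since $\delta_0$ is large, the list contains a family $U_1$ made of $c$ copies of every equitable coloring, and (i) holds with $U_1$ and single orbits as the families. Take $S$ from Lemma \ref{lemslack}, with $V$ as the only part. Off the diagonal, both $N$ and $S$ are constant up to $O(1)$. As $E$ has total sum zero, its entries are $O(1)$. Lemma \ref{lemswitch}, with $B=V$, $L=1$ and $X_1=\emptyset$, settles this case.

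From now on, $v\ge v_1$.

\subsection*{The smaller solution}
Choose $v_0$ with $v_0\equiv v\pmod{2q^2\theta}$ in case (D), and $v_0\equiv q\pmod{2q^2\theta}$ in case (C), such that
$$
h:=v-mv_0\quad\text{satisfies}\quad m\le h<h_1.
$$
Write $v_0=qL$ and
\begin{equation}\label{nzero}
n_0=\frac{\delta(v_0-1)}{\theta}+\nu q.
\end{equation}
In case (D) we take $\nu=0$, so that $n-n_0=\delta(v-v_0)/\theta$ is divisible by $2q^2$. In case (C) we have $(v_0-1)/\theta\equiv1$ and $\delta\equiv n\pmod q$, and we choose $0\le\nu<2q$ so that $n-n_0$ is again divisible by $2q^2$.

It follows that $v_0$ and $n_0$ belong to an admissible triple with the same value of $\delta$, which satisfies the hypothesis of (ii). Apply the inductive hypothesis to this triple. Label its points $(i,j)$, with $1\le i\le L$ and $1\le j\le q$, so that the sets in (ii) are given by the values of $i$. By \eqref{gram}, its Gram matrix $G_0$ is
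\begin{equation}\label{gzero}
G_0\bigl((i,j),(i',j')\bigr)=
\begin{cases}
\theta n_0 & \text{if } i=i',\ j=j',\\
-\delta-\mu\nu & \text{if } i=i',\ j\ne j',\\
-\delta & \text{if } i\ne i'.
\end{cases}
\end{equation}
We have $n\asymp\delta mL$ and $n_0\le n/(8q)$.

Let $X$ be a set divided into $q$ \emph{fibers} of size $m$. Take $V$ to be the disjoint union of $L$ copies $X_1,\ldots,X_L$ of $X$ and a set $B$ of size $h$. Each $Y_i=X_i\cup B$ is a copy of $Y=X\cup B$. The first $n_0$ colorings of $V$, which we call \emph{old}, come from the smaller solution: the whole $j$-th fiber of $X_i$ is given the color of $(i,j)$. Their values on $B$ are specified below.

\subsection*{Colorings for the stars}
For an equitable coloring $H$ of $Y$, let $u_j$ be the sum of $e(H(x))$ over the $j$-th fiber, let $u=u_1+\cdots+u_q$, and let $w$ be the sum over all of $Y$. Thus $|w|^2=\omega(v)$. Put
$$
\Phi_1(H)=|u|^2,\qquad \Phi_2(H)=\sum_j\Bigl|u_j-\frac uq\Bigr|^2,\qquad \Phi_3(H)=\langle u,w\rangle,
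$$
and extend these functions additively to multisets of colorings.

Let $\Gamma$ be the group generated by the shifts $H\mapsto H+t$, the permutations of $B$, and the permutations of $X$ that map fibers to fibers. Let $\cU$ be the set of all equitable colorings of $Y$. Let $\cF$ be the set of colorings of $X$ that use each color $m/q$ times on every fiber, and put $F=|\cF|$. Finally, let
$$
T=m(\delta h+\tau),\qquad\text{so that}\qquad T\asymp\delta m^2.
$$

\begin{lemma}\label{lemholes}
There is a $\Gamma$-invariant multiset $\cH$ of equitable colorings of $Y$, containing $cF$ copies of $\cU$, such that $|\cH|\ll\delta m^{2/3}$ and
$$
\Phi_1(\cH)=T+O(1),\quad \Phi_2(\cH)=(1-1/q)T+O(1),\quad \Phi_3(\cH)=m\tau+O(1).
$$
\end{lemma}

\begin{proof}
Let $\kappa=\lfloor m^{2/3}\rfloor$, and fix the sizes of the color classes of an equitable coloring of $Y$. Suppose we prescribe how often each color occurs on each fiber, deviating from $m/q$ by at most $q\kappa$. Since $h\ge m$ and $m$ is large, we can color $B$ so that the classes have the fixed sizes.

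Say that a fiber has type $\pm$ if the color $0$ occurs $m/q\pm\kappa$ times, the color $q-1$ occurs $m/q\mp\kappa$ times, and all others occur $m/q$ times. We define three multisets by taking all images under $\Gamma$ of certain colorings.

For $\cH_1$, use one coloring in which all fibers have type $+$ and one in which all have type $-$. Then $\Phi_1(\cH_1)\gg\kappa^2|\cH_1|$ and $\Phi_2(\cH_1)=0$. Also $\Phi_3(\cH_1)=0$, because $w=0$ in case (D), while in case (C) the shifts act as isometries and the two types cancel.

For $\cH_2$, use a coloring with one fiber of type $+$, one of type $-$, and no deviation on the others. Here $u=0$, so $\Phi_1(\cH_2)=\Phi_3(\cH_2)=0$, and $\Phi_2(\cH_2)\gg\kappa^2|\cH_2|$.

The multiset $\cH_3$ is needed only if $q\nmid v$. In that case there are $s$ colors with the larger class size, where $0<s<q$, and $w$ is the sum of the corresponding vectors $e(t)$. On every fiber, use each of these colors $m/q+\kappa(q-s)$ times, and each of the others $m/q-\kappa s$ times. Then $u_j=q\kappa w$. So every member of $\cH_3$ has $\Phi_3=q^2\kappa\,\omega(v)$, $\Phi_1=q^2\kappa\,\Phi_3$ and $\Phi_2=0$.

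Start with $cF$ copies of $\cU$. As $\delta_0$ is large, their number of members and their contributions to the $\Phi_i$ are at most $\delta$ in absolute value. If $q\mid v$, then $\tau=0$ and $\Phi_3$ vanishes identically. If $q\nmid v$, then $\tau\asymp\delta$, and we add copies of $\cH_3$ until $\Phi_3=m\tau+O(1)$. This takes $\ll\delta m/\kappa$ colorings and contributes $\ll\delta m\kappa$ to $\Phi_1$. In either case, $\Phi_1$ and $\Phi_2$ are still below their required values. We now add copies of $\cH_1$ and $\cH_2$ until these values are reached up to $O(1)$. This takes $\ll T/\kappa^2\ll\delta m^{2/3}$ colorings.
\end{proof}

\subsection*{The new colorings}
Distribute the members of $\cH$ among the $f\in\cF$. Each $f$ receives $c$ copies of $\cU$, and the rest are dealt out evenly, $q$ at a time. This is possible because a shift-invariant multiset has size divisible by $q$. Attach to every member of $\cH$ a copy of one fixed matrix of type (a) from Lemma \ref{lemdiff}. The matrices that now belong to a given $f$ have a total number of columns which is a multiple of $2q$ and is $\ll\delta m^{2/3}L/F$.

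Write $(n-n_0)/q=\sum_f R_f$, where the $R_f$ are multiples of $2q$ that differ by at most $2q$. Then $R_f\gg\delta mL/F$. Since $m$ and $\delta_0$ are large, we can add one matrix of type (b) for each $f$, so that exactly $R_f$ columns belong to $f$.

A column $(a_1,\ldots,a_L)$ belonging to $f$ gives rise to a \emph{cell} of $q$ new colorings $\gamma_s$, $s\in\Z_q$. If $a_i\ne *$, we put
$$
\gamma_s(x)=f(x)+a_i+s\qquad(x\in X_i).
$$
If $a_i=*$, then all $q$ colorings of the cell are given the same values on $Y_i$. In the matrix attached to $H\in\cH$, these values are given by $H$. In a matrix of type (b), the $2q$ stars of row $i$ are given the shifts of a fixed equitable coloring of $Y$, each shift twice.

The cells with a star in row $i$ together form a balanced family. Indeed, each cell is balanced at the points outside $Y_i$, and the multiset of restrictions to $Y_i$ is shift-invariant. The size of this family is
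$$
q\bigl(|\cH|+2qF\bigr)\ll\delta m^{2/3}.
$$
This is at most $\eta n$, since $v\ge v_1$, and the $L$ families have at most $n/4$ members in all, since $m$ is large. The $i$-th family contains a sublist $U_i$ as in Lemma \ref{lemswitch}: take the colorings $\gamma_0$ that arise from the $c$ copies of $\cU$ belonging to one fixed $f$.

\subsection*{The remaining values on $B$}
We still have to color $B$ in the old colorings and in the cells without a star. Let $Z$ now denote the number of orbits of equitable colorings of $B$, so that $Z\le1/\eta$.

Take the balanced families of the smaller solution one by one, and assign each to an orbit that has so far received the fewest colorings. No orbit receives more than $n_0/Z+\eta n_0\le2n_0/Z$. Suppose that a family $\mathcal C$ is assigned to the orbit of $\beta$. We color $B$ by $\beta$ in all the old colorings that come from $\mathcal C$. For each $t\ne0$, we also take $|\mathcal C|/q$ unused cells without a star, and color $B$ by $\beta+t$ throughout these cells. The result is a balanced family of colorings of $V$, of size $q|\mathcal C|\le\eta n$. There are enough cells for this, and afterwards each orbit has been used in at most $2qn_0/Z\le n/(4Z)$ colorings.

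Next, take the unused cells without a star, $q$ at a time. For each batch choose a least used orbit, and color $B$ by its $q$ members, one for each cell. Every batch is a balanced family of size $q^2$. When no batch is left, more than $n/4$ colorings have been treated, so a most used orbit has received a batch. Hence any two orbits have been used equally often, up to $q^2$.

Fewer than $q$ cells remain. In each of them, color $B$ by $\beta+s$ in $\gamma_s$, for some equitable $\beta$, which makes the cell a balanced family. In the fewer than $q$ old colorings that remain, color $B$ in any equitable way.

We now have $n$ colorings of $V$ that satisfy (i). Each is equitable, since it is equitable on $B$ or on some $Y_i$, and uses all colors equally often outside that set.

\subsection*{The error matrix}
Take $S$ from Lemma \ref{lemslack}, the parts being $B$ and the fibers of the sets $X_i$. By \eqref{gram},
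\begin{equation}\label{err}
E(x,y)=-\frac{G(x,y)+\delta}{\mu}-S(x,y)\qquad(x\ne y).
\end{equation}
We estimate these entries in four steps.

\emph{Points in different sets $X_i$.} Let $x\in X_i$ and $y\in X_{i'}$ with $i\ne i'$. The old colorings contribute $-\delta$ to $G(x,y)$, by \eqref{gzero}. A cell with a star in row $i$ or $i'$ contributes nothing, because one point keeps its color while the other runs through all colors. Any other cell contributes
$$
\sum_{s\in\Z_q}\bigl\langle e(f(x)+a_i-a_{i'}+s),\,e(f(y)+s)\bigr\rangle .
$$
These terms cancel within each starred difference matrix. Thus $G(x,y)=-\delta$ and $E(x,y)=0$.

\emph{Points in the same set $X_i$.} The number of cells that belong to $f$ and have no star in row $i$ is independent of $f$, up to $O(1)$. So, apart from $O(1)$ colorings, the restrictions of the new colorings to $X_i$ form a multiset that is invariant under all permutations preserving the partition into fibers. Their contribution to $G(x,y)$ is therefore $g_1+O(1)$ for distinct points of the same fiber, and $g_2+O(1)$ for points of different fibers, with some numbers $g_1,g_2$. On the diagonal it is $\theta(n-n_0)$.

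The sums $u_j$ over the fibers of $X_i$ vanish in every cell without a star in row $i$. Each member of $\cH$ occurs $q$ times on $Y_i$, and $\sum_j|u_j|^2=\Phi_2+\Phi_1/q$. Hence Lemma \ref{lemholes} gives
\begin{align*}
qm\,\theta(n-n_0)+qm(m-1)g_1&=q\sum_{H\in\cH}\sum_j|u_j|^2+O(1)=qT+O(1),\\
q(q-1)m^2g_2&=q\sum_{H\in\cH}\Bigl(|u|^2-\sum_j|u_j|^2\Bigr)+O(1)=O(1).
\end{align*}
For points of different fibers, \eqref{gzero} now shows that $G(x,y)=-\delta+O(1)$. For distinct points of the same fiber, $G(x,y)=\theta n_0+g_1+O(1)$, so that
\begin{align*}
(m-1)G(x,y)&=m\theta n_0-\theta n+\delta h+\tau+O(1)\\
&=\delta(v-m)+\tau-\theta n+O(1)=-\delta(m-1)-\sigma+O(1),
\end{align*}
by \eqref{nzero} and \eqref{tausigma}. In both cases, \eqref{err} yields $E(x,y)=O(1)$.

\emph{One point in $X_i$ and one in $B$.} A family of colorings that is constant on $B$ and balanced on $X_i$ contributes nothing to $G(x,y)$. This disposes of all colorings except those in which $Y_i$ is colored by way of $\cH$, and $O(1)$ others. The contribution from $\cH$ is the same for all $qmh$ pairs in $X_i\times B$, by invariance, and its total is
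$$
q\sum_{H\in\cH}\langle u,w-u\rangle=q(m\tau-T)+O(1)=-qmh\delta+O(1).
$$
So $G(x,y)=-\delta+O(1)$ and $E(x,y)=O(1)$.

\emph{Points in $B$.} Apart from $O(L)$ colorings, the restrictions of the whole list to $B$ form a multiset that is invariant under all permutations of $B$. Thus the off-diagonal entries of $E$ on $B\times B$ are equal up to $O(L)$. The total sum of $E$ is zero, and the entries outside $B\times B$ add up to $O(L)$. It follows that $E(x,y)=O(L)$ on $B\times B$.

The hypotheses of Lemma \ref{lemswitch} therefore hold with $K=O(1)$. As $K$ does not depend on $c$, the lemma applies if $c$ was chosen large enough. It produces a list with $N=\lambda-S$ off the diagonal. This list still satisfies (i), and it satisfies (ii) by Lemma \ref{lemslack}. Since $S\ge0$, the induction is complete. \qed

\section{Proof of Theorems \ref{thmdes} and \ref{thmcode}}\label{secmain}

\begin{proof}[Proof of Theorem \ref{thmdes}]
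Write $\rho=\alpha/q$ in lowest terms, and consider case (D) with $n=b$. Since $k=\alpha v/q$ and $r=\alpha b/q$ are integers, $q$ divides $v$ and $b$. By \eqref{rb},
$$
\delta=\alpha^2b-q^2\lambda=\alpha^2 b-\frac{\alpha(\alpha v-q)b}{v-1}=\frac{\theta b}{v-1}.
$$
Hence $(v,b,\lambda)$ is admissible, and $\delta\ge\delta_0$ if $b\ge\delta_0v$. For each coloring provided by Theorem \ref{thmcol}, take as a block the $k$ points with colors $0,\ldots,\alpha-1$. Every pair of points lies in at most $\lambda$ blocks. As $b\binom k2=\lambda\binom v2$, every pair lies in exactly $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcode}]
Consider case (C) with $\lambda=n-d$. Then $\delta=qd-(q-1)n$, which is at least $\delta_0$ if $C\ge\delta_0/q$. By \eqref{turan}, the inequality $d\binom M2\le n\,t_q(M)$ is equivalent to
\begin{equation}\label{plotkin}
\delta(M-1)+n\omega(M)/M\le\theta n.
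\end{equation}
Let $v=P_q(n,d)$. Since $d\le n$, we have $v\ge q$. If $v=q$, the constant words attain the bound, so assume $v>q$. Inequality \eqref{plotkin} holds for $M=v$ and fails for $M=v+1$. Thus
$$
\theta n<\delta v+\frac{n\,\omega(v+1)}{v+1}.
$$
With \eqref{omegabd}, this first gives $\theta n<2\delta v$. The last term is then less than $\delta q^2/(2\theta)\le q\delta$, so that $\theta n\le\delta(v+q)$. Hence $(v,n,\lambda)$ is admissible. Let $\gamma_1,\ldots,\gamma_n$ be the colorings provided by Theorem \ref{thmcol}. Any two of the $v$ words $(\gamma_1(x),\ldots,\gamma_n(x))$, $x\in V$, agree in at most $n-d$ places. Therefore $A_q(n,d)\ge v=P_q(n,d)$.
\end{proof}

\end{document}
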